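\documentclass{amsart}

\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{parskip}

\newcommand\ZZ{\mathbb{Z}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\FF{\mathbb{F}}
\newcommand\PR{\mathbb{P}}
\newcommand\CC{\mathcal{C}}
\newcommand\GG{\mathcal{G}}
\newcommand\PP{\mathcal{P}}
\newcommand\NN{\mathcal{N}}
\newcommand\EE{\mathcal{E}}
\newcommand\BB{\mathcal{B}}
\newcommand\VV{\mathcal{V}}
\newcommand\sx{\mathsf{x}}
\newcommand\sy{\mathsf{y}}
\newcommand\pp{\mathfrak{p}}
\newcommand\qq{\mathfrak{q}}
\newcommand\nn{\mathfrak{n}}
\newcommand\leg[2]{\left(\frac{#1}{#2}\right)}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{prop}{Proposition}

\title{The $2$-class groups of quadratic fields in thin families}
\author{Claude}
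\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Smith proved that the $2$-parts of the class groups of quadratic fields obey the Cohen--Lenstra--Gerth law. We show that the whole law still holds in families with only $X^{\theta+o(1)}$ members of discriminant up to $X$, where $\theta>0.618\ldots$. The prime factors of the discriminant may be confined to any set with counting function of order $x^{\theta}/\log x$ that satisfies two weak conditions on quadratic characters. The primes of the form $a^2+c^4$ or $a^2+2c^4$ are an example. The main tool is a power-saving large sieve for higher R\'edei symbols of any length over sparse sets of primes.
\end{abstract}

\maketitle

\section{Introduction}

Let $\CC(d)$ be the narrow class group of $\QQ(\sqrt{d})$, written additively. Genus theory determines $\CC(d)/2\CC(d)$, so what remains to be understood at the prime $2$ is the group
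$$\GG(d)=2\,\CC(d)[2^{\infty}].$$
Put $\nu=0$ for imaginary fields and $\nu=1$ for real fields. The heuristics of Cohen and Lenstra \cite{CL}, as extended by Gerth \cite{Gerth2}, predict that $\GG(d)$ is isomorphic to a given finite abelian $2$-group $G$ with probability
\begin{equation}\label{law}
\rho_{\nu}(G)=\frac{1}{|G|^{\nu}\,|\Aut G|}\prod_{i>\nu}\left(1-2^{-i}\right).
\end{equation}
For the family of all quadratic fields, the prediction for the rank of $\GG(d)$ was proved by Fouvry and Kl\"uners \cite{FK}, after work of Gerth \cite{Gerth1}. The full prediction was proved by Smith \cite{Smith1, Smith2}.

Such theorems give no information about a family of density zero. Milovic \cite{Milovic} studied the fields $\QQ(\sqrt{-p})$, where $p$ runs over the Friedlander--Iwaniec primes $a^2+c^4$ \cite{FI} with $c$ even. He showed that in this thin family half of the class numbers divisible by $8$ are divisible by $16$, as the heuristics suggest. Koymans \cite{Koymans} later proved the same for the family of all primes. These results concern one power of $2$. Koymans and Pagano \cite{KP} treated all powers of $2$ in the family attached to the negative Pell equation, which has about $X/\sqrt{\log X}$ members up to $X$. For families given by values of polynomials, Koymans, Pagano and Sofos \cite{KPS} obtained bounds for averages of torsion subgroups. We know of no earlier proof of the whole law \eqref{law} in a family with $O(X^{1-\delta})$ members up to $X$.

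We prove it for a large class of such families. Throughout the paper we fix a real number $\theta$ with
$$\frac{\sqrt5-1}{2}<\theta\leq 1.$$
We consider sets $\PP$ of odd primes such that, for large $x$,
\begin{equation}\tag{P1}
\#\{p\in\PP:\ p\leq x\}\asymp \frac{x^{\theta}}{\log x}
\end{equation}
and
\begin{equation}\tag{P2}
\sum_{\substack{p\in\PP,\ p\leq x\\ p\equiv 3\bmod 4}}p^{-\theta}\gg\log\log x,
\end{equation}
and such that, for every integer $e$ which is not a square,
\begin{equation}\tag{P3}
\sum_{\substack{p\in\PP,\ (e/p)=-1}}p^{-\theta}=\infty.
\end{equation}
Let $\NN(X)$ be the set of squarefree positive integers $n\leq X$ all of whose prime factors lie in $\PP$. It has $X^{\theta+o(1)}$ elements.

\begin{theorem}\label{thm1}
Suppose that $\PP$ satisfies (P1)--(P3). Then for every finite abelian $2$-group $G$,
$$\lim_{X\rightarrow\infty}\frac{\#\{n\in\NN(X):\ \GG(\pm n)\cong G\}}{\#\NN(X)}=\rho_{\nu}(G),$$
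where $\nu=0$ for the minus sign and $\nu=1$ for the plus sign.
\end{theorem}

We do not assume that $\PP$ is equidistributed in any arithmetic progression, let alone that it satisfies a Chebotarev theorem. A condition like (P3) is needed to avoid forced elements of $\GG$. For example, if every $p\in\PP$ is $\pm1$ modulo $8$, then $\GG(-n)\neq0$ for all $n>1$ in $\NN(X)$ with $n\equiv1\bmod 4$.

\begin{corollary}\label{cor1}
The conclusion of Theorem \ref{thm1} holds in each of the following cases.

(i) $\PP$ is the set of odd primes of the form $a^2+c^4$ or $a^2+2c^4$. Here $\theta=3/4$.

(ii) $\PP$ is the set of odd primes of the form $\lfloor a^{1/\theta}\rfloor$, where $17/18<\theta<1$.
\end{corollary}

In particular, among the imaginary fields in these families for which $\GG$ is cyclic and non-trivial, the proportion with $2^k\mid\#\GG$ is $2^{1-k}$ for every $k\geq1$.

The proof also allows us to insert into the discriminant one completely arbitrary prime, which may be far larger than the rest of the discriminant. The next theorem, and nothing else in this paper, uses the recent result \cite{QRH} that Dirichlet $L$-functions have no zeros with real part greater than $7/8$.

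\begin{theorem}\label{thm2}
Let $G$ be a finite abelian $2$-group and let $\varepsilon>0$. There is a constant $C$ with the following property. For every odd prime $m$ and every $X\geq (\log 3m)^{C}$, the proportion of odd squarefree $n\leq X$ prime to $m$ for which $\GG(\pm mn)\cong G$ differs from $\rho_{\nu}(G)$ by at most $\varepsilon$.
\end{theorem}

Both theorems rest on one analytic estimate. In Section 2 we attach a $2$-adic integer $\mu(a,b;J)$ to two primes $a,b$ and a finite set of primes $J$. Modulo $2$ it is a Legendre symbol when $J$ is empty, and in general it is a higher R\'edei symbol. It depends on auxiliary choices, but it is defined for \textit{all} $a$, $b$ and $J$, and our bounds are uniform in these choices. Call a set of odd primes \textit{$x$-sparse} if it lies in $[1,x]$ and has at most $x^{\theta}$ elements.

\begin{prop}\label{sieve}
Let $k\geq1$. There are constants $C,\delta>0$, depending only on $k$ and $\theta$, such that the following holds. Suppose that $3\leq y\leq Y_i\leq x^{1/C}$ for $0\leq i\leq k$. Let $Q,P,Z_1,\ldots,Z_k$ be disjoint sets, where $Q$ is $x$-sparse, $P$ is $Y_0$-sparse and $Z_i$ is $Y_i$-sparse. Let $g$ be a product of functions on $Q\times P\times Z_1\times\cdots\times Z_k$, each of which is bounded by $1$ and independent of at least one of the $k+2$ variables. Then
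$$\sum_{q,p,z_1,\ldots,z_k}g(q,p,z_1,\ldots,z_k)\,(-1)^{\mu(q,p;\{z_1,\ldots,z_k\})}\ll_{k,\theta}\frac{\log x}{y^{\delta}}\,(xY_0Y_1\cdots Y_k)^{\theta}.$$
\end{prop}

For $k=1$ and $\theta=1$ this is a variant of the trilinear large sieve of Koymans and Smith \cite{KS}.

Several ideas in the proofs come from earlier work. Differencing over cubes of primes, and controlling the result by bilinear character sums over a number field, are due to Smith \cite{Smith1, Smith2}. The description of class groups by Fox derivatives is due to Morishita \cite{Morishita}, and builds on the presentations of Galois groups in Koch's book \cite{Koch}. High moments have been used to treat sparse character sums since the work of Linnik. Our main observation is that, in the language of Fox derivatives, the sum of the symbols over a cube is a \textit{single} quadratic residue symbol in a multiquadratic field. Its conductor is small enough to tolerate sparse sets, with a threshold for $\theta$ that does not depend on $k$. We do not use Smith's theorems.

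Our method needs discriminants with many prime factors. It therefore does not settle \cite[Conjecture 1]{Milovic}, according to which $2^k$ divides the class number of $\QQ(\sqrt{-p})$ for a proportion $2^{-k}$ of the primes $p$. Also, (P2) excludes sets made up entirely of primes $1$ modulo $4$, such as the primes $a^2+c^4$ on their own.

\section{Class groups and linking matrices}

Put $p^{\ast}=(-1)^{(p-1)/2}p$ for an odd prime $p$, and $2^{\ast}=-4$. Let $\Sigma$ be a finite set of primes containing $2$ and all the primes under discussion. No constant in this paper depends on $\Sigma$.

\subsection{Generators and relations}
Fix an embedding $\overline{\QQ}\rightarrow\overline{\QQ}_v$ for every place $v$. For $p\in\Sigma$, let $L_p=\QQ_p^{\mathrm{ur}}(\sqrt{p^{\ast}})$. The group $\Gal(L_p/\QQ_p)\cong\ZZ/2\ZZ\times\widehat{\ZZ}$ is generated by the inertia element $\sigma_p$ of order $2$ and the Frobenius element $\varphi_p$ that fixes $\sqrt{p^{\ast}}$.

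Let $\Gamma$ be the Galois group of the maximal pro-$2$ extension of $\QQ$ which is unramified at the finite primes outside $\Sigma$ and whose completion at each $p\in\Sigma$ lies in $L_p$. This extension contains $\sqrt{p^{\ast}}$ for all $p\in\Sigma$. We view $\sigma_p$ and $\varphi_p$ as elements of $\Gamma$, and we write $\varphi_{\infty}\in\Gamma$ for complex conjugation. Every quadratic field is ramified at a finite prime, so no open subgroup of index $2$ contains all the $\sigma_p$. Hence they generate $\Gamma$.

Let $F$ be the free pro-$2$ group on symbols $\sx_p$, $p\in\Sigma$, and map it onto $\Gamma$ by $\sx_p\mapsto\sigma_p$. For each $v\in\Sigma\cup\{\infty\}$ choose, once and for all, a preimage $\sy_v\in F$ of $\varphi_v$. Put $\mathsf{r}_p=[\sx_p,\sy_p]$ and $\mathsf{r}_{\infty}=\sy_{\infty}^2$. The elements $\sx_p^2$ and $\mathsf{r}_v$ are trivial in $\Gamma$. We need the following converse, a variant of the presentations in \cite[Chapter 11]{Koch}.

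\begin{lemma}\label{lift}
Let $v_0$ be either $\infty$ or an odd prime in $\Sigma$. Let $f$ be a continuous homomorphism from $F$ to a finite $2$-group $H$. Suppose that $f(\sx_p)^2=1$ for all $p\in\Sigma$ and that $f(\mathsf{r}_v)=1$ for all $v\neq v_0$. Then $f$ factors through $\Gamma$.
\end{lemma}

\begin{proof}
We use induction on $|H|$. Let $Z$ be a central subgroup of order $2$. By induction, $f$ modulo $Z$ defines a homomorphism $\overline{\psi}:\Gal(\overline{\QQ}/\QQ)\rightarrow H/Z$.

At every place $v\neq v_0$, the restriction of $\overline{\psi}$ has a lift $\psi_v$ with values in $H$. For $p\in\Sigma$ we send $\sigma_p$ to $f(\sx_p)$ and $\varphi_p$ to $f(\sy_p)$. At $\infty$ we send complex conjugation to $f(\sy_{\infty})$. At the other primes we take an unramified lift. The obstruction to lifting $\overline{\psi}$ is thus an element of the Brauer group of $\QQ$ with at most one non-zero local invariant. It vanishes, and there is a global lift $\psi$.

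Suppose that $v_0=p$ is finite. Then $\psi$ is tame at $p$, and it sends a generator of tame inertia into $f(\sx_p)Z$, hence to an element of order at most $2$. So the restriction of $\psi$ at $p$ factors through $\Gal(L_p/\QQ_p)$. Twisting this restriction by a ramified quadratic character if necessary, we get a local lift $\psi_p$ with $\psi_p(\sigma_p)=f(\sx_p)$ in this case too.

At each finite prime $p$, the lifts $\psi$ and $\psi_p$ differ by a character with values in $Z$, and almost all of these characters are unramified. Since $\Gal(\QQ^{\mathrm{ab}}/\QQ)=\prod_p\ZZ_p^{\times}$, we can twist $\psi$ by a global character so that it agrees with $\psi_p$ on inertia for every $p$. Now $\psi$ factors through $\Gamma$ and sends each $\sigma_p$ to $f(\sx_p)$, so it induces $f$.
\end{proof}

\subsection{The symbols and the matrix}
Let $R$ be the group ring over $\ZZ_2$ of the quotient $(\ZZ/2\ZZ)^{\Sigma}$ of $F$. A cocycle on $F$ can be prescribed freely on the generators. For $b\in\Sigma$, let $\partial_b:F\rightarrow R$ be the Fox derivative, that is, the continuous map with
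$$\partial_b(gh)=\partial_b g+g\,\partial_b h,\qquad \partial_b\sx_b=1,\qquad \partial_b\sx_a=0\quad(a\neq b).$$
The products $\prod_{j\in J}(\sx_j-1)$ with $J\subset\Sigma$ form a basis of $R$. For $a\in\Sigma\cup\{\infty\}$ we define $\mu(a,b;J)\in\ZZ_2$ by
\begin{equation}\label{defmu}
\partial_b\sy_a=\sum_{J\subset\Sigma}\mu(a,b;J)\prod_{j\in J}(\sx_j-1).
\end{equation}
Modulo $2$, the number $\mu(a,b;\emptyset)$ is the exponent of $\sx_b$ in $\sy_a$, so it describes the action of $\varphi_a$ on $\sqrt{b^{\ast}}$. Thus
\begin{equation}\label{legendre}
(-1)^{\mu(a,b;\emptyset)}=\leg{b^{\ast}}{a}\qquad(a\neq b),
\end{equation}
where the right side is the Kronecker symbol, or the sign of $b^{\ast}$ if $a=\infty$.

Now let $S\subset\Sigma$ contain an odd prime $a_0$, and let $D=\prod_{p\in S}p^{\ast}$. The character $\chi$ of $K=\QQ(\sqrt{D})$ sends $\sx_p$ to $-1$ for $p\in S$ and to $1$ otherwise. For $b\in S$ put
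\begin{equation}\label{defN}
N_{ab}=\chi(\partial_b\sy_a)=\sum_{J\subset S}(-2)^{|J|}\mu(a,b;J).
\end{equation}
We define a matrix $A$ over $\ZZ_2$. Its columns are indexed by $S\setminus\{a_0\}$. Its rows are indexed by $S\setminus\{a_0\}$, together with $\infty$ if $D>0$. With the convention $u_{a_0}=0$, it acts by
\begin{equation}\label{defA}
(Au)_a=\sum_{b\in S,\ b\neq a}N_{ab}(u_b-u_a),\qquad (Au)_{\infty}=\sum_{b\in S}N_{\infty b}u_b.
\end{equation}
So $A$ has $\nu$ more rows than columns. By \eqref{legendre}, its reduction modulo $2$ is a R\'edei matrix.

\begin{prop}\label{matrix}
Let $W=\QQ_2/\ZZ_2$. Then $\GG(D)$ is isomorphic to the kernel of $A$ on $W^{S\setminus\{a_0\}}$.
\end{prop}

\begin{proof}
Let $\Gamma$ act on $W$ through $\chi$, and let $\Gamma_K$ be the kernel of $\chi$. Consider the continuous cocycles $\kappa:\Gamma\rightarrow W$ which vanish at $\sigma_{a_0}$ and at $\sigma_p$ for all $p\notin S$. The restriction of $\kappa$ to $\Gamma_K$ is a character. It is unramified at all finite primes, because the inertia groups above $S$ meet $\Gamma_K$ trivially.

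Conversely, the narrow Hilbert $2$-class field of $K$ lies in the extension defining $\Gamma$, and $\sigma_{a_0}$ acts on its Galois group over $K$ by inversion. As $\Gamma=\Gamma_K\rtimes\langle\sigma_{a_0}\rangle$, each element of $\Hom(\CC(D),W)$ extends to exactly one cocycle $\kappa$ of the above kind.

Such a cocycle is determined by the vector $u$ with $u_b=\kappa(\sigma_b)$. Given any $u$, let $\kappa$ be the corresponding cocycle on $F$, so that $\kappa(\sy_a)=\sum_{b\in S}N_{ab}u_b$. We apply Lemma \ref{lift} with $v_0=a_0$ to $f=(\kappa,\chi):F\rightarrow W\rtimes\{\pm1\}$, which has finite image. We have $f(\sx_p)^2=1$ for all $p$, and $f(\mathsf{r}_p)=1$ for $p\notin S$. For $a\in S$, the relation $\kappa(\sx_a\sy_a)=\kappa(\sy_a\sx_a)$ reads
$$2\kappa(\sy_a)=(1-\chi(\sy_a))u_a.$$
Since $1-\chi$ is itself a cocycle, we have $1-\chi(\sy_a)=2\sum_{b\in S}N_{ab}$. So for $a\neq a_0$ the relation is $2(Au)_a=0$. Finally, $\kappa(\sy_{\infty}^2)=(1+\chi(\sy_{\infty}))\kappa(\sy_{\infty})$, which is $0$ if $D<0$ and $2(Au)_{\infty}$ if $D>0$.

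Hence $\Hom(\CC(D),W)\cong\ker(2A)$. As $W$ is divisible, $2\ker(2A)=\ker A$.
\end{proof}

\subsection{The pairings}
For any matrix $A$ over $\ZZ_2$ and any $k\geq1$, put
$$U_k=\{u\bmod 2:\ Au\equiv0\bmod 2^k\},\qquad V_k=\{v\bmod 2:\ v^TA\equiv0\bmod 2^k\}.$$
Using lifts $u$ and $v$ as in these definitions, define a pairing
$$B_k:V_k\times U_k\rightarrow\FF_2,\qquad B_k(v,u)=2^{-k}v^TAu\bmod 2.$$
It does not depend on the lifts, since $2^{-k}Au$ and $2^{-k}v^TA$ are integral.

\begin{lemma}\label{pairings}
Suppose that $A$ has $\nu$ more rows than columns and that its kernel over $W$ is finite. Let $r_k$ be the number of cyclic factors of this kernel of order at least $2^k$.

(i) We have $\dim U_k=r_k$ and $\dim V_k=r_k+\nu$. The left and right kernels of $B_k$ are $V_{k+1}$ and $U_{k+1}$.

(ii) Replacing $A$ by $A+2^kT$ leaves $U_k$, $V_k$ and $B_1,\ldots,B_{k-1}$ unchanged, and adds $v^TTu$ to $B_k(v,u)$.
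\end{lemma}

\begin{proof}
For (i), put $A$ in Smith normal form. Part (ii) follows from the definitions.
\end{proof}

\section{Proof of Theorem 1}

We prove a statement which also covers Theorem \ref{thm2}. Assume (P1) and (P2), and let $X$ tend to infinity along a sequence. Let $m=m(X)$ be $1$ or an odd prime, and remove $m$ from $\PP$. In place of (P3), assume that for each fixed integer $e\neq0$ and each $j\in\{0,1\}$,
\begin{equation}\tag{P3$'$}
\sum_{\substack{p\in\PP,\ p\leq X\\ (em^j/p)=-1}}p^{-\theta}\rightarrow\infty
\end{equation}
along those $X$ for which $em^j$ is not a square. For $m=1$ this is (P3). We will show that
\begin{equation}\label{goal}
\#\{n\in\NN(X):\ \GG(\pm mn)\cong G\}=(\rho_{\nu}(G)+o(1))\,\#\NN(X).
\end{equation}
Implied constants may depend on $\PP$ and $G$. The letter $\delta$ denotes a positive constant which may change from line to line.

Besides Proposition \ref{sieve} we use its analogue for Legendre symbols. Both are proved in Section 4.

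\begin{lemma}\label{bilinear}
Let $3\leq Y\leq x$. Let $P$ be $Y$-sparse, let $Q$ be $x$-sparse and disjoint from $P$, and let $|\alpha_p|,|\beta_q|\leq1$. Then
$$\sum_{p\in P}\sum_{q\in Q}\alpha_p\beta_q\leg{p}{q}\ll\frac{\log x}{Y^{\delta}}\,(xY)^{\theta}.$$
\end{lemma}

\subsection{Types}
Put
$$L=\log\log X,\qquad y=\exp(L^3).$$
Write $n\in\NN(X)$ as $n=n_0p_1\cdots p_t$, where the prime factors of $n_0$ are at most $y$ and $y<p_1<\cdots<p_t$. Let $x_i$ be the power of $2$ with $x_i/2<p_i\leq x_i$. The \textit{type} of $n$ consists of $n_0$, the numbers $x_1,\ldots,x_t$, the classes of the $p_i$ modulo $8$, and the symbols $(p_i/\ell)$ for the primes $\ell\mid mn_0$.

Given a small constant $c>0$, we call a type \textit{good} if the following conditions hold.
\begin{itemize}
\item[(T1)] The $x_i$ are distinct, $t\leq L/c$, and $n_0$ has at most $\sqrt{L}$ prime factors.
\item[(T2)] At least $cL$ of the $p_i$ are $3$ modulo $4$.
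\item[(T3)] Each of the following two sets has at least $cL$ elements:
$$I_1=\{i<t:\ \log x_i\leq(\log X)^{1/3}\},\qquad I_2=\{i<t:\ \log x_i\geq(\log X)^{2/3}\}.$$
\item[(T4)] For every positive or negative divisor $e\neq1$ of $2mn_0$, there is a prime $a\mid n$ with $a\neq p_t$ and $(e/a)=-1$.
\end{itemize}
By quadratic reciprocity, (T4) depends only on the type. The next proposition is proved in Section 5.

\begin{prop}\label{typical}
If $c$ is small enough, then all but $o(\#\NN(X))$ elements of $\NN(X)$ have a good type.
\end{prop}

Fix a good type that occurs in $\NN(X)$. Its integers correspond to the tuples
$$(p_1,\ldots,p_t)\in P_1\times\cdots\times P_t\quad\text{with}\quad p_1\cdots p_t\leq X/n_0,$$
where $P_i$ is the set of primes of $\PP$ that are allowed in position $i$. These sets are disjoint, $P_i$ is $x_i$-sparse by (P1), and $x_1\cdots x_t\leq2^tX/n_0$. We write $\EE$ for any quantity of size at most
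$$\exp(O(L^2))\,y^{-\delta}(X/n_0)^{\theta}.$$
There are $\exp(O(L^2))$ good types with a given $n_0$, and $\sum n_0^{-\theta}\leq\exp(O(L))$ by (P1). Since $\#\NN(X)\gg X^{\theta}/\log X$, an error of $\EE$ in every good type has total size $o(\#\NN(X))$.

By \cite[Lemma 13.11]{IK}, the indicator function of $p_1\cdots p_t\leq X/n_0$ can be written as
\begin{equation}\label{cutoff}
\int_{-\infty}^{\infty}h(\tau)(p_1\cdots p_t)^{i\tau}d\tau,\qquad\text{where}\quad\int_{-\infty}^{\infty}|h(\tau)|\,d\tau\ll\log X.
\end{equation}
So in applying Lemma \ref{bilinear} or Proposition \ref{sieve}, this condition costs only a factor $\log X$.

For $n$ of the given type, let $D$ be the discriminant of $\QQ(\sqrt{\pm mn})$, and let $A$ be the matrix \eqref{defA} with $a_0=p_t$. Let $S_0$ be the set of primes dividing $D$ other than the $p_i$. It depends only on the type, and $s=|S_0|\leq\sqrt{L}+2$. Let $S_0'=S_0$ if $D<0$, and $S_0'=S_0\cup\{\infty\}$ if $D>0$. Put $d=t-1$ and $I=\{1,\ldots,d\}$. We label the rows of $A$ by $S_0'\sqcup I$ and the columns by $S_0\sqcup I$.

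\subsection{The matrix modulo $2$}
Let $M$ be the reduction of $A$ modulo $2$. Its left and right kernels are $V_1$ and $U_1$. By \eqref{legendre}, the rows in $S_0'$ and the columns in $S_0$ are determined by the type. For an odd prime $a$ we have $(a^{\ast}/b)=(b/a)$ for primes $b\neq a$, and $(a^{\ast}/\infty)=(-1/a)$. Hence (T4) gives
\begin{equation}\label{indep}
\text{the rows in $S_0'$ are linearly independent, and so are the columns in $S_0$.}
\end{equation}

Consider the symbols $(p_i/p_j)$ with $i<j\leq t$. Any non-empty product of them has sum $\EE$ over the type. To see this, choose a factor $(p_i/p_j)$, fix the other primes, and apply \eqref{cutoff} and Lemma \ref{bilinear}. So all patterns of these symbols occur equally often, up to $\EE$.

The symbols with $j<t$ give the off-diagonal entries of the block $I\times I$. Changing $(p_i/p_t)$ changes the diagonal entry $M_{ii}$ and nothing else. Therefore, up to an error $\EE$ in every count, $M$ is distributed like the random matrix
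\begin{equation}\label{model}
M=M_0+H,
\end{equation}
where $M_0$ is fixed and $H$ is a uniformly random symmetric matrix supported on $I\times I$.

Let $M'$ be the square matrix obtained by omitting the row $\infty$, if there is one. The alternating matrix $\Omega=M'+M'^T$ does not depend on $H$. For $i\neq j$ in $I$, we have $\Omega_{ij}=1$ exactly when $p_i\equiv p_j\equiv3\bmod4$. By (T2), the block of $\Omega$ on $I\times I$ has rank at least $cL-2$.

Call $M$ \textit{generic} if, for $j=1$ and for $j=2$, every linear functional on $V_1\times U_1$ is equal to $(v,u)\mapsto v_i+u_i$ for at least $\sqrt{L}$ indices $i\in I_j$. Let $\pi_{\nu}(r)$ be the limit as $N\rightarrow\infty$ of the probability that a uniformly random $(N+\nu)\times N$ matrix over $\FF_2$ has a right kernel of dimension $r$.

\begin{lemma}\label{random}
Fix $r\geq0$. As $X\rightarrow\infty$, the following hold for the random matrix \eqref{model}, uniformly over good types.

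(i) The probability that $\dim U_1=r$ tends to $\pi_{\nu}(r)$.

(ii) The probability that $\dim U_1=r$ and $M$ is not generic tends to $0$.
\end{lemma}

\begin{proof}
Write $\bar{u}$ for the restriction of a vector $u$ to $I$. By \eqref{indep}, restriction is injective on $U_1$ and on $V_1$. If $\bar{u}_1,\ldots,\bar{u}_a$ are linearly independent, then $(H\bar{u}_1,\ldots,H\bar{u}_a)$ is uniformly distributed over the tuples $(w_1,\ldots,w_a)$ with $\bar{u}_i^Tw_j=\bar{u}_j^Tw_i$ for all $i,j$. There are $2^{ad-\binom{a}{2}}$ such tuples.

(i) Let $K_0$ be the space of vectors killed by the rows in $S_0'$. It has dimension $d-\nu$ by \eqref{indep}. Fix $a\geq1$. All but a proportion $O(2^{s-d})$ of the tuples $(u_1,\ldots,u_a)\in K_0^a$ have linearly independent restrictions. Such a tuple lies in $U_1$ with probability $2^{\binom{a}{2}-ad}$ if
\begin{equation}\label{iso}
u_i^T\Omega u_j=0\quad\text{for all }i<j,
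\end{equation}
and with probability $0$ otherwise.

The rank $\varrho$ of $\Omega$ on $K_0$ is at least $cL-2s-4$, which tends to infinity. Take a non-empty sum of the forms in \eqref{iso}, and average the corresponding sign first over a vector $u_i$ that occurs in it. This shows that its mean over $K_0^a$ is at most $2^{-\varrho}$ in absolute value. So \eqref{iso} holds for a proportion $2^{-\binom{a}{2}}+o(1)$ of $K_0^a$.

It follows that the expected number of injections $\FF_2^a\rightarrow U_1$ tends to $2^{-a\nu}$. The limit is the same for uniformly random matrices, and these moments determine the limiting distribution \cite[Theorem 3.1]{Wood}.

(ii) Call $w\in\FF_2^I$ \textit{unbalanced} if, for $j=1$ or $j=2$,
$$\Big|\sum_{i\in I_j}(-1)^{w_i}\Big|>2^{-2r-2}|I_j|.$$
By (T3) and Hoeffding's inequality, the proportion of unbalanced vectors is $O(e^{-\delta L})$.

Suppose that $\dim U_1=r$, and that $\bar{v}+\bar{u}$ is not unbalanced for any non-zero $(v,u)\in V_1\times U_1$. This space has dimension $2r+\nu$. By orthogonality, each functional on it then occurs for at least $2^{-2r-2}|I_j|$ indices in $I_j$. So $M$ is generic once $X$ is large.

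It remains to bound the expected number of non-zero $(v,u)\in V_1\times U_1$ with $\bar{v}+\bar{u}$ unbalanced. There are three cases.
\begin{itemize}
\item One of $v,u$ is zero. There are $O(2^{s+d}e^{-\delta L})$ candidates, and each has probability at most $2^{-d}$.
\item The vectors $\bar{v},\bar{u}$ are non-zero and distinct. There are $O(2^{2s+2d}e^{-\delta L})$ candidates. Since $H$ is symmetric, each has probability at most $2^{1-2d}$.
\item We have $\bar{v}=\bar{u}\neq0$. Add the equations $Mu=0$ and $M^Tv=0$ in the coordinates $I$. We find that the image of $\bar{u}$ under the block $I\times I$ of $\Omega$ is determined by the coordinates of $u$ and $v$ outside $I$. So there are $O(2^{2s+d-cL})$ candidates, and each has probability at most $2^{-d}$.
\end{itemize}
As $s\leq\sqrt{L}+2$, the total is $o(1)$.
\end{proof}

\subsection{The higher pairings}

\begin{lemma}\label{higher}
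Fix $k\geq1$. Among the integers of a good type, consider those with a given generic matrix $M$ and given pairings $B_1,\ldots,B_{k-1}$. Then all pairings on $V_k\times U_k$ occur equally often as $B_k$, up to an error $\EE$.
\end{lemma}

\begin{proof}
The spaces $V_k\subset V_1$ and $U_k\subset U_1$ are determined by the given data. Let $\Lambda$ be a non-zero linear functional on the space of pairings on $V_k\times U_k$. It suffices to show that the sum of $(-1)^{\Lambda(B_k)}$ over our integers is $\EE$.

There are non-zero functionals $\alpha$ on $V_1$ and $\beta$ on $U_1$ such that $\Lambda$ takes the value $1$ on the pairing $\alpha(v)\beta(u)$. As $M$ is generic, we can choose $k+2$ distinct positions as follows:
\begin{itemize}
\item one position in $I_2$ at which $v_i+u_i=\alpha(v)$ on $V_1\times U_1$;
\item one position in $I_1$ at which $v_i+u_i=\beta(u)$;
\item $k$ positions in $I_1$ at which $v_i+u_i=0$.
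\end{itemize}
Call the primes in these positions $q$, $p$ and $z_1,\ldots,z_k$, and let $\VV$ be the set of these $k+2$ variables. Using the same letters for the positions, we have
\begin{equation}\label{choice}
v_q=\alpha(v),\qquad u_p=\beta(u),\qquad u_q=v_p=u_{z_i}=v_{z_i}=0
\end{equation}
for all $v\in V_1$ and $u\in U_1$. We fix all the other primes.

By \eqref{defN}, for $a\neq b$ we have
$$N_{ab}=\sum_{J\subset\VV}(-2)^{|J|}\mu'(a,b;J),\qquad \mu'(a,b;J)=\sum_{J'\subset S\setminus\VV}(-2)^{|J'|}\mu(a,b;J\cup J').$$
The number $\mu'(a,b;J)$ depends only on those variables which lie in $\{a,b\}\cup J$. Here it is essential that the $\sy_a$ were chosen independently of $D$.

We divide the range of the variables into cells, by prescribing $\mu'(a,b;J)$ modulo $2^{k+1}$ whenever $\{a,b\}\cup J$ does not contain $\VV$. There are $\exp(O(L^2))$ cells. The indicator function of a cell is a function $g$ of the kind allowed in Proposition \ref{sieve}.

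If $\{a,b\}\cup J$ contains $\VV$, then $|J|\geq k$. The corresponding term vanishes modulo $2^{k+1}$ unless $a,b\in\VV$ and $J=\VV\setminus\{a,b\}$. So on each cell
$$A\equiv A_0+2^kT\bmod 2^{k+1},$$
where $A_0$ is constant and, by \eqref{defA},
$$v^TTu\equiv\sum_{\substack{a,b\in\VV\\ a\neq b}}\mu(a,b;\VV\setminus\{a,b\})\,v_a(u_b-u_a)\bmod2.$$
By \eqref{choice}, only the term $(a,b)=(q,p)$ survives on $V_1\times U_1$. It equals
$$\mu(q,p;\{z_1,\ldots,z_k\})\,\alpha(v)\beta(u).$$
By Lemma \ref{pairings}(ii), the conditions on $M$ and $B_1,\ldots,B_{k-1}$ hold either on the whole cell or nowhere on it. In the first case,
$$(-1)^{\Lambda(B_k)}=\pm(-1)^{\mu(q,p;\{z_1,\ldots,z_k\})}$$
with a sign depending only on the cell.

The size conditions of Proposition \ref{sieve} hold for large $X$, by the definitions of $I_1$ and $I_2$. We apply it together with \eqref{cutoff}. Summing over the cells and over the primes that were fixed, we obtain the bound $\EE$.
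\end{proof}

\subsection{End of the proof}
Let $2^k$ annihilate $G$. By Proposition \ref{matrix}, whether $\GG(D)\cong G$ is determined by the numbers $r_1,\ldots,r_{k+1}$ of Lemma \ref{pairings}. Lemmas \ref{random} and \ref{higher} show that these numbers are distributed as follows in each good type, up to a proportion $o(1)$ and an error $\EE$. First, $r_1$ has distribution $\pi_{\nu}$. Then, given $r_1,\ldots,r_j$, the number $r_{j+1}$ is the dimension of the right kernel of a uniformly random $(r_j+\nu)\times r_j$ matrix over $\FF_2$.

By Lemma \ref{pairings}, the same description holds for a Haar-random $(N+\nu)\times N$ matrix over $\ZZ_2$, in the limit $N\rightarrow\infty$. The kernel of such a matrix on $W^N$ is dual to the cokernel of its transpose. This is isomorphic to $G$ with limiting probability $\rho_{\nu}(G)$; see \cite{FW} and \cite{Wood}. Summing over the good types and using Proposition \ref{typical}, we obtain \eqref{goal}. Theorem \ref{thm1} is the case $m=1$.

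\section{Proof of Proposition 1}

We will twice use the following count. If $P$ is $Y$-sparse, then the number of tuples in $P^{2r}$ in which every prime occurs an even number of times is at most
\begin{equation}\label{diag}
(2r)^rY^{\theta r}.
\end{equation}

\subsection{Proof of Lemma \ref{bilinear}}
Let $\BB$ be the sum in the lemma. Choose an integer $r\geq1$ with $x^{2/3}\leq Y^r\leq x^{4/3}$. For $q\in Q$ we can write
$$\Big(\sum_{p\in P}\alpha_p\leg{p}{q}\Big)^r=\sum_{n\leq Y^r}b_n\leg{n}{q},$$
where $n$ is odd and squarefree and $\sum|b_n|^2$ is bounded by \eqref{diag}. Heath-Brown's quadratic large sieve \cite[Theorem 1]{HB} gives
$$\sum_{q\in Q}\Big|\sum_{n\leq Y^r}b_n\leg{n}{q}\Big|^2\ll_{\varepsilon}(xY^r)^{\varepsilon}(x+Y^r)\sum_n|b_n|^2.$$
By the choice of $r$ we have $x+Y^r\leq2(xY^r)^{3/5}$. H\"older's inequality now yields
$$\left(\frac{|\BB|}{(xY)^{\theta}}\right)^{2r}\ll_{\varepsilon}(2r)^r(xY^r)^{3/5-\theta+\varepsilon}.$$
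Since $\theta>3/5$ and $r\ll\log x$, the lemma follows.

\subsection{Reduction to a bilinear sum}
Let $\mathcal{S}$ be the sum in Proposition \ref{sieve}. Splitting it into $4^k$ parts, we may assume that the symbols $(z_i^{\ast}/p)$ and $(z_i^{\ast}/q)$ have prescribed values. We include the conditions on $p$ in a factor of $g$ that is independent of $q$, and the conditions on $q$ in a factor that is independent of $p$.

We apply the Cauchy--Schwarz inequality $k$ times. The $i$th application doubles the variable $z_i$. It removes those factors of $g$, other than the ones independent of $p$ or of $q$, which are independent of $z_i$. We get
\begin{equation}\label{CS}
\left(\frac{|\mathcal{S}|}{(xY_0\cdots Y_k)^{\theta}}\right)^{2^k}\leq\frac{1}{(Y_1\cdots Y_k)^{2\theta}}\sum_{z_1,z_1'\in Z_1}\cdots\sum_{z_k,z_k'\in Z_k}\frac{|\BB(z,z')|}{(xY_0)^{\theta}},
\end{equation}
where
$$\BB(z,z')=\sum_{p\in P}\sum_{q\in Q}\alpha_p\beta_q(-1)^{\lambda(q,p)},\qquad\lambda(q,p)=\sum_J\mu(q,p;J).$$
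Here $J$ runs over the $2^k$ sets obtained by choosing one of $z_i,z_i'$ for each $i$. The coefficients $\alpha_p$ and $\beta_q$ depend on $z$ and $z'$ and are bounded by $1$.

The terms with $z_i=z_i'$ for some $i$ contribute $O(y^{-\theta})$ to \eqref{CS}. We fix one of the other terms, and put $Y=Y_0$. It suffices to prove that
\begin{equation}\label{need}
\BB(z,z')\ll(\log x)\,Y^{-\delta}(xY)^{\theta}.
\end{equation}
Let $E$ be the field generated by the square roots of $z_i^{\ast}(z_i')^{\ast}$ for $1\leq i\leq k$. It has degree $2^k$, and its discriminant satisfies $|d_E|\leq x^{k2^k/C}$. Because of the prescribed symbols, $\alpha_p$ and $\beta_q$ are supported on primes that split completely in $E$. We discard all other primes from $P$ and $Q$. Our fixed embeddings determine primes $\pp\mid p$ and $\qq\mid q$ of $E$, of norms $p$ and $q$.

\subsection{The sum over a cube as a quadratic character}
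Let $\Delta=\Gal(E/\QQ)$. The map $F\rightarrow\Delta$ sends $\sx_{z_i}$ and $\sx_{z_i'}$ to the same element $\tau_i$, and all other generators to $1$. The $\tau_i$ form a basis of $\Delta$. Put $\tau=\tau_1\cdots\tau_k$, and let $\bar{\partial}_p$ be the composite of $\partial_p$ with $R\rightarrow\FF_2[\Delta]$.

In $\FF_2[\Delta]$ we have $(\tau_i-1)^2=0$. Hence $\tau$ occurs in the image of $\prod_{j\in J}(\sx_j-1)$ exactly when $J$ is one of the $2^k$ sets above. By \eqref{defmu},
\begin{equation}\label{coeff}
\lambda(q,p)\bmod 2\ \text{ is the coefficient of $\tau$ in }\ \bar{\partial}_p\sy_q.
\end{equation}
Call two primes of $P$ \textit{equivalent} if they give the same value of $\bar{\partial}_p\sy_b$ for each $b\in\{z_1,z_1',\ldots,z_k,z_k'\}$. The number of equivalence classes is bounded in terms of $k$.

\begin{lemma}\label{character}
Let $p$ and $p_0$ be distinct equivalent primes of $P$. There is a quadratic Hecke character $\psi_p$ of $E$, whose conductor has finite part $\tau\pp\cdot\tau\pp_0$, such that
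$$\psi_p(\qq)=(-1)^{\lambda(q,p)+\lambda(q,p_0)}\qquad\text{for all }q\in Q.$$
\end{lemma}

\begin{proof}
The cocycle $\xi=\bar{\partial}_p+\bar{\partial}_{p_0}$, together with the map $F\rightarrow\Delta$, defines a homomorphism $f:F\rightarrow\FF_2[\Delta]\rtimes\Delta$. Every $f(\sx_b)$ has order at most $2$. We check that it commutes with $f(\sy_b)$.

If $b$ is $p$ or $p_0$, then both elements lie in $\FF_2[\Delta]$, because $b$ splits completely in $E$. If $b$ is $z_i$ or $z_i'$, then both lie in $\Delta$, because $p$ and $p_0$ are equivalent. For all other $b$ we have $f(\sx_b)=1$. So $\xi$ is a cocycle on $\Gamma$, by Lemma \ref{lift} with $v_0=\infty$.

Let $\Gamma_E\subset\Gamma$ be the subgroup fixing $E$. The restriction of $\xi$ to $\Gamma_E$ is a homomorphism. Let $\psi_p$ be $-1$ raised to its coefficient of $\tau$.

The inertia groups above the $z_i$ and $z_i'$ meet $\Gamma_E$ trivially. For any other $b\in\Sigma$, the inertia groups above $b$ are generated by the elements $h\sigma_bh^{-1}\in\Gamma_E$ with $h\in\Gamma$, and
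$$\xi(h\sigma_bh^{-1})=h\,\xi(\sigma_b).$$
This is the image of $h$ in $\Delta$ if $b\in\{p,p_0\}$, and it is $0$ otherwise. So the finite primes at which $\psi_p$ ramifies are exactly $\tau\pp$ and $\tau\pp_0$, and the ramification there is tame. Finally, $\varphi_q\in\Gamma_E$ is a Frobenius element at $\qq$, and \eqref{coeff} gives the value of $\psi_p(\qq)$.
\end{proof}

\subsection{End of the proof of Proposition 1}
We may restrict $p$ to one equivalence class. Choose $p_0$ in this class and remove it, at a cost of $x^{\theta}$. By Lemma \ref{character}, what remains of $\BB(z,z')$ is bounded by
$$\BB=\sum_{q\in Q}\Big|\sum_p\alpha_p\psi_p(\qq)\Big|.$$
Since $\theta^2+\theta>1$, we can fix $\gamma$ with
$$\frac{1-\theta}{\theta}<\gamma<\theta.$$
Let $r$ be the least integer with $Y^r\geq x^{\gamma}$, so that $Y^r\leq x^{\gamma+1/C}$. By H\"older's inequality and positivity,
$$\BB^{2r}\ll x^{\theta(2r-1)}\sum_{\nn}e^{-N\nn/x}\Big|\sum_p\alpha_p\psi_p(\nn)\Big|^{2r},$$
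where $\nn$ runs over the non-zero ideals of the ring of integers of $E$. We expand the power as a sum over $2r$-tuples of primes.

If every prime occurs in the tuple an even number of times, we bound the sum over $\nn$ trivially by $O_{k,\varepsilon}(x^{1+\varepsilon})$.

If some prime $p$ occurs an odd number of times, then the product $\psi$ of the $2r$ characters is ramified at $\tau\pp$. So $\psi$ is a non-principal character, to a modulus whose finite part has norm at most $Y^{2r+1}$. Its $L$-function is entire. We write the sum over $\nn$ as a Mellin integral, move to the line with real part $\varepsilon$, and use the convexity bound. This gives
$$\sum_{\nn}e^{-N\nn/x}\psi(\nn)\ll_{k,\varepsilon}x^{\varepsilon}\left(|d_E|Y^{2r+1}\right)^{1/2+\varepsilon}.$$
If $\psi$ is imprimitive, the missing Euler factors are absorbed by the $\varepsilon$. The implied constant does not depend on $r$.

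Together with \eqref{diag}, these bounds give
$$\left(\frac{\BB}{(xY)^{\theta}}\right)^{2r}\ll(2r)^rx^{1-\theta-\theta\gamma+\varepsilon}+x^{-\theta+\varepsilon}\left(x^{2\gamma+(k2^k+3)/C}\right)^{1/2+\varepsilon}.$$
For $\varepsilon$ small and $C$ large, the right side is $O((2r)^rx^{-2\delta})$ for some $\delta>0$, and $Y^r\leq x$. Taking $2r$th roots and using $r\ll\log x$, we obtain \eqref{need}. This completes the proof of Proposition \ref{sieve}.

\section{Proof of Proposition 3}

In this section the letters $p$, $p'$, $\ell$ and $a$ denote primes of $\PP$. By (P1) and partial summation, there are constants $c_1,c_2>0$ such that, for $2\leq u\leq v$,
\begin{equation}\label{mertens}
c_1\log\frac{\log v}{\log u}-O(1)\leq\sum_{u<p\leq v}p^{-\theta}\leq c_2\log\frac{\log v}{\log u}+O(1).
\end{equation}
Similarly, $\sum_{p\leq v}p^{-\theta}\log p\ll\log v$ and $\sum_{p\leq v}\log p\ll v^{\theta}$.

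\subsection{Comparison with a product measure}
Put $\Pi=\prod_{p\leq X}(1+p^{-\theta})$. Let $\PR$ be the probability measure which gives mass $n^{-\theta}/\Pi$ to each squarefree product $n$ of primes $p\leq X$. Under $\PR$ the events $p\mid n$ are independent, with probabilities between $p^{-\theta}/2$ and $p^{-\theta}$. We claim that
\begin{equation}\label{size}
\#\NN(u)\ll\frac{u^{\theta}\Pi}{\log 2u}\quad(1\leq u\leq X),\qquad\#\NN(X)\gg\frac{X^{\theta}\Pi}{\log X}.
\end{equation}
For the upper bound, we have
$$\sum_{n\in\NN(u)}\log n\leq\sum_{n'\in\NN(u)}\ \sum_{p\leq u/n'}\log p\ll u^{\theta}\Pi,$$
and we add to this the estimate $\log(2u/n)\ll(u/n)^{\theta}$.

For the lower bound, consider the squarefree products $n'$ of primes $p\leq X^{\eta}$, weighted by $n'^{-\theta}$. Their total weight is $\gg_{\eta}\Pi$, and the mean of $\log n'$ is $O(\eta\log X)$. For a small fixed $\eta$, half of the weight therefore lies on $n'\leq X^{1/3}$. We multiply these $n'$ by the primes $p$ with $X^{1/3}<p\leq X/n'$ and use (P1). This proves \eqref{size}.

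Now fix any $\eta\in(0,1/2)$. Let $\mathcal{A}$ be a set of squarefree integers whose membership depends only on the prime factors up to $X^{\eta}$. Then
$$\sum_{n\in\mathcal{A}\cap\NN(X)}\log n\leq\sum_{p\leq X^{\eta}}\#\NN(X/p)\log p+\sum_{n'\in\mathcal{A}\cap\NN(X)}\ \sum_{p\leq X/n'}\log p.$$
The right side is $O((\eta+\PR(\mathcal{A}))X^{\theta}\Pi)$. The integers $n\leq\sqrt{X}$ are negligible, so
\begin{equation}\label{transfer}
\frac{\#(\mathcal{A}\cap\NN(X))}{\#\NN(X)}\ll\eta+\PR(\mathcal{A})+o(1).
\end{equation}
The same estimate, with the second sum absent, shows that only a proportion $O(\eta)+o(1)$ of $\NN(X)$ has no prime factor above $X^{\eta}$. Each of the remaining integers has at most $1/\eta$ such factors, and $p_t$ is one of them. We will let $\eta$ tend to $0$ at the end.

\subsection{Conditions (T1)--(T3)}
Under $\PR$, the number of prime factors of $n$ in a given set has variance at most its mean. By \eqref{mertens}, the mean is $O(\log L)$ for the primes up to $y$, and $O(L)$ for the primes up to $X^{\eta}$. By \eqref{mertens} and (P2), it is $\gg L$ for the primes in $(y,X^{\eta}]$ of each of the three kinds in (T2) and (T3). So Chebyshev's inequality and \eqref{transfer} dispose of (T1)--(T3), apart from the requirement that the $x_i$ be distinct.

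By \eqref{size} and (P1), the number of $n$ that violate this requirement is at most
$$\sum_{x}\ \sum_{\substack{x/2<p<p'\leq x\\ pp'\leq X}}\#\NN\left(\frac{X}{pp'}\right)\ll X^{\theta}\Pi\sum_x\frac{1}{(\log x)^2\log(2+X/x^2)},$$
where $x$ runs over the powers of $2$ in $(y,2\sqrt{X}]$. The last sum is
$$\ll\frac{1}{\log y\,\log X}+\frac{L}{(\log X)^2},$$
so the number of these $n$ is $o(\#\NN(X))$.

\subsection{Condition (T4)}
A \textit{witness} for $e$ is a prime $a\mid n$ with $a\leq X^{\eta}$ and $(e/a)=-1$. Let $\mathcal{A}$ be the set of $n$ for which some divisor $e\neq1$ of $2mn_0$ has no witness. By \eqref{transfer}, it suffices to show that $\PR(\mathcal{A})\rightarrow0$.

Fix a large number $w$. Suppose first that all prime factors of $\gcd(e,n_0)$ are at most $w$. Then $e=e'm^j$, where $e'$ lies in a fixed finite set and $j\in\{0,1\}$. The primes in $(X^{\eta},X]$ contribute only $O_{\eta}(1)$ to the sum in (P3$'$). So with probability $1-o(1)$ all these $e$ have witnesses.

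Otherwise write $e=e_0\ell$, where $\ell>w$ is the largest prime factor of $\gcd(e,n_0)$. Let $Y\leq2y$ be the power of $2$ with $Y/2<\ell\leq Y$. Then $e_0=\pm2^im^jg$, where $i,j\in\{0,1\}$ and $g$ is a squarefree product of primes of $\PP$ up to $Y$. The probability that $g\ell\mid n$ is at most $(g\ell)^{-\theta}$, and $\sum_gg^{-\theta}\ll(\log Y)^{c_2}$.

We look for a witness in the interval $(Y,Y']$, where $Y'=\exp((\log Y)^B)$ and $B$ is a large constant. We have $Y'\leq X^{\eta}$ for large $X$. Fix $e_0$. Applying Lemma \ref{bilinear} to dyadic ranges of $a$, we get
$$\sum_{Y/2<\ell\leq Y}\Big|\sum_{Y<a\leq Y'}\leg{e_0\ell}{a}a^{-\theta}\Big|\ll Y^{\theta-\delta}(\log Y)^{2B}.$$
So the inner sum is at most $1$ in absolute value for all but $O(Y^{\theta-\delta/2})$ primes $\ell$. For these non-exceptional $\ell$, \eqref{mertens} gives
$$\sum_{\substack{Y<a\leq Y'\\ (e_0\ell/a)=-1}}a^{-\theta}\geq\frac{c_1(B-1)}{2}\log\log Y-O(1).$$
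If $B$ is large enough, the probability that none of these primes $a$ divides $n$ is $O((\log Y)^{-c_2-2})$. This event is independent of the event $g\ell\mid n$.

Summing over $e_0$ and over all $\ell$, exceptional or not, we see that each $Y$ contributes $O((\log Y)^{-2})$ to $\PR(\mathcal{A})$. Hence
$$\PR(\mathcal{A})\ll\frac{1}{\log w}+o(1).$$
As $w$ and $\eta$ are arbitrary, Proposition \ref{typical} is proved.

\section{Proofs of Corollary 1 and Theorem 2}

\subsection{Proof of Corollary \ref{cor1}}
For (i) we use Xiao's extension \cite[Theorem 1.1]{Xiao} of the theorem of Friedlander and Iwaniec. It states the following. Let $f$ be a primitive positive definite integral binary quadratic form with $f(x,1)\not\equiv x(x+1)\bmod2$. Then the number of pairs $(a,c)$ such that $f(a,c^2)$ is a prime up to $X$ is asymptotic to a positive constant times $X^{3/4}/\log X$.

A prime has boundedly many representations by $f$. So the cases $f=x^2+y^2$ and $f=x^2+2y^2$ give (P1).

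Now let $e\neq1$ be squarefree, and put $q=4|e|$. We claim that there are $d\in\{1,2\}$ and $\lambda\in\ZZ$ such that $\lambda^2+d$ is prime to $q$ and
$$\leg{e}{\lambda^2+d}=-1.$$
Suppose that $e$ has a prime factor $\ell\geq5$. Take $d=2$, and fix $\lambda$ modulo $q/\ell$ so that it is odd and divisible by the other odd prime factors of $e$. As $\lambda$ runs modulo $\ell$, the symbols $((\lambda^2+2)/\ell)$ have sum $-1$ and at most two of them vanish. So both signs occur, and one of them gives the claim. In the remaining cases take $(d,\lambda)=(2,3)$ for $e\in\{-1,2,-3,6\}$, take $(1,2)$ for $e\in\{-2,3\}$, and take $(1,4)$ for $e=-6$.

The form $f(x,y)=(qx+\lambda y)^2+dy^2$ satisfies Xiao's hypotheses. Each large prime $p=f(a,c^2)$ lies in $\PP$ and is congruent to $(\lambda^2+d)c^4$ modulo $q$, so that $(e/p)=-1$. This proves (P3), and the case $e=-1$ proves (P2).

For (ii), \cite[Theorem 8]{BBBSW} implies that each fixed reduced residue class modulo $q$ contains asymptotically $x^{\theta}/(\varphi(q)\log x)$ primes of $\PP$ up to $x$. This gives (P1)--(P3).

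\subsection{Proof of Theorem \ref{thm2}}
If the theorem fails, then it fails along a sequence of pairs $(m,X)$ with $\log X/\log\log3m\rightarrow\infty$. Take $\theta=1$, and let $\PP$ be the set of all odd primes. By \eqref{goal}, it suffices to verify (P3$'$).

If $em^j$ is not a square, then $\chi=(4em^j/\cdot)$ is a non-principal character modulo $q=4|e|m$. By \cite{QRH}, the function $L(s,\chi)$ has no zeros with real part greater than $7/8$. The explicit formula then gives
$$\sum_{p\leq x}\chi(p)\log p\ll x^{7/8}(\log qx)^2.$$
So the sum of $\chi(p)/p$ over $(\log q)^{32}<p\leq X$ is bounded, and
$$\sum_{\substack{p\leq X\\ \chi(p)=-1}}\frac1p\geq\frac12\log\frac{\log X}{\log\log3m}-O_e(1).$$
The right side tends to infinity, which finishes the proof.

\begin{thebibliography}{99}

\bibitem{BBBSW} R. C. Baker, W. D. Banks, J. Br\"udern, I. E. Shparlinski, and A. J. Weingartner. Piatetski-Shapiro sequences. \textit{Acta Arith.}, 157:37--68, 2013.

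\bibitem{CL} H. Cohen and H. W. Lenstra, Jr. Heuristics on class groups of number fields. In \textit{Number theory, Noordwijkerhout 1983}, Lecture Notes in Math. 1068, pages 33--62. Springer, 1984.

\bibitem{FK} \'E. Fouvry and J. Kl\"uners. On the 4-rank of class groups of quadratic number fields. \textit{Invent. Math.}, 167:455--513, 2007.

\bibitem{FI} J. Friedlander and H. Iwaniec. The polynomial $X^2+Y^4$ captures its primes. \textit{Ann. of Math. (2)}, 148:945--1040, 1998.

\bibitem{FW} E. Friedman and L. C. Washington. On the distribution of divisor class groups of curves over a finite field. In \textit{Th\'eorie des nombres (Quebec, 1987)}, pages 227--239. de Gruyter, 1989.

\bibitem{Gerth1} F. Gerth III. The 4-class ranks of quadratic fields. \textit{Invent. Math.}, 77:489--515, 1984.

\bibitem{Gerth2} F. Gerth III. Extension of conjectures of Cohen and Lenstra. \textit{Exposition. Math.}, 5:181--184, 1987.

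\bibitem{HB} D. R. Heath-Brown. A mean value estimate for real character sums. \textit{Acta Arith.}, 72:235--275, 1995.

\bibitem{IK} H. Iwaniec and E. Kowalski. \textit{Analytic number theory}. American Mathematical Society, 2004.

\bibitem{Koch} H. Koch. \textit{Galois theory of $p$-extensions}. Springer, 2002.

\bibitem{Koymans} P. Koymans. The 16-rank of $\QQ(\sqrt{-p})$. \textit{Algebra Number Theory}, 14:37--65, 2020.

\bibitem{KP} P. Koymans and C. Pagano. On Stevenhagen's conjecture. \textit{Acta Math.}, to appear.

\bibitem{KPS} P. Koymans, C. Pagano, and E. Sofos. Elliptic fibrations and $3\cdot2^k$. arXiv:2409.02080.

\bibitem{KS} P. Koymans and A. Smith. Sums of rational cubes and the $3$-Selmer group. arXiv:2405.09311.

\bibitem{Milovic} D. Milovic. The infinitude of $\QQ(\sqrt{-p})$ with class number divisible by $16$. arXiv preprint, February 2015.

\bibitem{Morishita} M. Morishita. Analogies between knots and primes, 3-manifolds and number rings. arXiv:0904.3399.

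\bibitem{QRH} OpenAI. The quasi-Riemann hypothesis: a zero-free half-plane $\Re s>7/8$. Preprint, github.com/openai/math, September 2026.

\bibitem{Smith1} A. Smith. $2^{\infty}$-Selmer groups, $2^{\infty}$-class groups, and Goldfeld's conjecture. arXiv:1702.02325.

\bibitem{Smith2} A. Smith. The distribution of $\ell^{\infty}$-Selmer groups in degree $\ell$ twist families I, II. arXiv:2207.05674, arXiv:2207.05143.

\bibitem{Wood} M. M. Wood. Random integral matrices and the Cohen--Lenstra heuristics. \textit{Amer. J. Math.}, 141:383--398, 2019.

\bibitem{Xiao} S. Y. Xiao. Prime values of $f(a,b^2)$ and $f(a,p^2)$, $f$ quadratic. arXiv:2111.04136.

\end{thebibliography}

\end{document}
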